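\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}\newcommand{\V}{\mathbb{V}}
\newcommand{\Ob}{\mathcal{O}}\newcommand{\Res}{\mathcal{R}}
\newcommand{\Cum}{\operatorname{Cum}}\newcommand{\Op}{\operatorname{Op}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{hyp}[theo]{Assumption}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Expansions to all orders in stochastic homogenization of nonlinear elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider uniformly monotone nonlinear elliptic systems on a discrete torus of side $L$, with independent random constitutive laws of arbitrary contrast. We prove that the expectation and all joint cumulants of macroscopic observables have complete asymptotic expansions in powers of $L^{-1}$ and $\log L$. The expansion of the cumulant of order $n$ starts at $L^{-(n-1)d}$, and its first $d$ terms contain no logarithm. An example shows that a logarithm may appear in the next one. The main tool is a regularity estimate for an equation from which the low frequencies have been removed.
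\end{abstract}

\maketitle

\section{Introduction}

Homogenization replaces an equation with rapidly varying coefficients by an effective one. Once convergence is known, one wants to describe the error. For periodic media there is a complete asymptotic expansion, both for linear equations \cite{BLP} and for nonlinear ones \cite{CS}. For random media, the two-scale expansion stops at order $L^{-d/2}$, where $L$ is the ratio of scales, because fluctuations then dominate \cite{DO}. Expectations may behave better, as they do for time discretizations of stochastic differential equations \cite{TT}. We ask whether they can be expanded to every order when the equation is nonlinear.

We consider the system
\begin{equation}\label{eq:main}
\nabla^*\big(A(\omega_x,e_L(x))-f(x/L)\big)=0,\qquad e_L=\xi_0+\nabla u_L,\qquad x\in\T_L=(\Z/L\Z)^d .
\end{equation}
The $\omega_x$ are independent and identically distributed, the map $A(\omega_x,\cdot)$ is smooth and uniformly monotone, $f$ is a smooth forcing and $\xi_0$ is a mean slope. The quantities of interest are the averages
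\begin{equation}\label{eq:obs}
\Ob_L=L^{-d}\sum_{x\in\T_L}g(x/L)\,\Phi(\omega_x,e_L(x)).
\end{equation}
They include averages of the gradient, of the flux and of the energy. For $f=0$, $g=1$ and $\Phi=A$, this is the representative volume approximation of the homogenized law. Our result has the form
\begin{equation}\label{eq:rough}
\E\,\Ob_L\sim\sum_{j\ge0}L^{-j}P_j(\log L),
\end{equation}
where the $P_j$ are polynomials, with a similar expansion for every cumulant. Precise statements are in Section~\ref{sec:results}.

For linear equations, averages have been studied in connection with the Bourgain--Spencer conjecture, which predicts a local effective description in the whole space up to any order below $2d$. At small contrast this was proved, with a loss depending on the contrast, in \cite{B,KL,DGL}. The loss was recently reduced to a logarithm in \cite{BS}. At arbitrary contrast, Duerinckx \cite{D} reached every order below $d$. On the torus, the bias of the representative volume method was bounded in \cite{GNO}, and its leading term, of order $L^{-d}$, was identified in \cite{CJOX}.

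Less is known for nonlinear equations. The qualitative theory goes back to \cite{DM}, and algebraic rates to \cite{AS}. Higher-order linearizations are studied in \cite{AFK,H}. The closest results are those of Fischer and Neukamm \cite{FN}, who obtain the optimal first-order rate and error bounds for representative volumes, and of Clozeau and Gloria \cite{CG}, who treat operators with $p$-growth. These works give bounds on the error. We know of no expansion such as \eqref{eq:rough} in the literature on nonlinear equations.

The proof has two parts. We first remove from the equation all frequencies below $1/R$, where $R$ is of order $L^{1/2}$. The solution of the truncated equation depends almost locally on the medium. We show that its derivatives of every order with respect to the applied field grow more slowly than any power of $R$. The low frequencies can then be restored by a convergent iteration, and every cumulant becomes a finite sum of integrals indexed by graphs, up to an arbitrarily small error. In the second part we expand these integrals in powers of $R/L$. The coefficients depend on $R$ in a way that we do not compute. Since the cumulant itself does not depend on $R$, a comparison of neighbouring scales gives \eqref{eq:rough}.

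Several ingredients come from elsewhere. Writing the equation as a fixed point for the Helmholtz projection is classical, and is the starting point of \cite{B}. Combining a Meyers estimate with a concentration inequality is due to Naddaf and Spencer \cite{NS}. Effective nonlinearities with a frequency cutoff come from renormalization theory \cite{Pol}, and are used for singular stochastic equations in \cite{Duch}. The sector decomposition of Section~\ref{sec:graph} is that of Hepp \cite{Hepp}.

We work on the lattice, with periodic boundary conditions. The whole space, domains with boundary and continuum media are not treated. For systems in dimension $d\ge3$ we assume that the homogenized solution is smooth.

Sections~\ref{sec:setting} and~\ref{sec:ass} contain the notation and the assumptions, and Section~\ref{sec:results} the statements. The regularity estimate is proved in Section~\ref{sec:reg} and the expansion in Section~\ref{sec:exp}.

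\section{Setting}\label{sec:setting}

We fix $d\ge2$ and $m\ge1$, and set $\V=\R^{m\times d}$ and $\jb x=(1+|x|^2)^{1/2}$. Constants may depend on the data of the problem and on the orders of derivatives and weights. They never depend on the scales $r,R,L$.

\subsection{Fields and Fourier multipliers}

A field is a map from $\Z^d$ to $\V$, and $\|\cdot\|_s$ is the $\ell^s$ norm. Fields on $\T_L$ are viewed as periodic fields. For $u:\Z^d\to\R^m$, we set $\nabla u(x)=(u(x+\mathbf e_i)-u(x))_{i\le d}$, and $\nabla^*$ is the adjoint of $\nabla$. For a function $F$ on $\T^d=\R^d/\Z^d$, we write $F^\sharp(x)=F(x/L)$.

For $k\in[-\pi,\pi]^d\setminus\{0\}$, let $\Pi(k)$ be the orthogonal projection onto the complex matrices $a\otimes(e^{\mathrm ik_i}-1)_{i\le d}$, $a\in\mathbb C^m$. Let $\bar\Pi(k)$ be the projection onto the matrices $a\otimes k$, and set $\Pi(0)=\bar\Pi(0)=0$. The corresponding multipliers are the projections onto discrete and continuous gradients. We have $|\partial^\alpha\Pi(k)|\le C|k|^{-|\alpha|}$. Moreover $(s,\vartheta)\mapsto\Pi(s\vartheta)$ extends smoothly to $[0,2]\times\mathbb S^{d-1}$, with value $\bar\Pi(\vartheta)$ at $s=0$.

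Fix a smooth even function $\chi$ with values in $[0,1]$, equal to $1$ for $|k|\le\frac12$ and to $0$ for $|k|\ge1$. For $r\ge2$, we denote by
\[
\chi_r,\quad S_r,\quad \Pi_r,\quad K_r
\qquad\text{the multipliers}\qquad
\chi(rk),\quad\chi(rk/2),\quad\chi(rk)\Pi(k),\quad(1-\chi(rk))\Pi(k).
\]
Thus $\Pi=K_r+\Pi_r$ and $\Pi_r=S_r\Pi_r=\Pi_rS_r$. The kernel of $S_r$ is bounded by $C_Mr^{-d}\jb{x/r}^{-M}$ for every $M$. Suppose that a smooth periodic symbol obeys the same derivative bounds as $\Pi$ and vanishes for $|k|\le1/(2r)$. A dyadic decomposition shows that its kernel is bounded by
\begin{equation}\label{eq:kernel}
C_M\jb x^{-d}\jb{x/r}^{-M}.
\end{equation}
In particular its norm on $\ell^\infty$ is at most $C\log r$. This applies to $K_r$.

\subsection{Elements of probability}

Let $(\omega_x)_{x\in\Z^d}$ be i.i.d., with values in a measurable space. The periodized medium $\omega^L$ is the periodic extension of $(\omega_x)_{x\in[0,L)^d}$. On any cube of side $L$ it has the same law as $\omega$.

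When $R$ is the large parameter, we write $X\prec a$, or $X=O_\prec(a)$, if
\[
\|X\|_{L^q(\Omega)}\le C_{q,\eta}R^\eta a\qquad\text{for all }q<\infty,\ \eta>0 .
\]
The bound is required to be uniform in the other parameters. For a supremum, it means domination by a random variable satisfying the bound. The relation $\prec$ is stable under sums, products and maxima of polynomially many terms. It is unchanged if $R$ is replaced by a positive power of $R$. A quantity is \emph{negligible} if it is $O(R^{-N})$ for all $N$. If $|X|/a$ has a deterministic polynomial bound, then $X\prec a$ if and only if $\{|X|>R^\eta a\}$ has negligible probability for every $\eta>0$.

Let $X$ be a function of $\omega$, and let $X^w$ be obtained by resampling $\omega_w$. The moment inequality of \cite[Theorem~2]{BBLM} gives
\begin{equation}\label{eq:ES}
\sum_w|X-X^w|^2\le a^2\ \text{ a.s.}\qquad\Longrightarrow\qquad\|X-\E X\|_{L^q(\Omega)}\le C_q\,a .
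\end{equation}
We also use the Leonov--Shiryaev formula \cite{LS} for the joint cumulant of $n$ products of random variables. It is the sum, over the partitions of the factors which connect the $n$ products, of the product of the cumulants of the blocks.

\section{Assumptions and properties of the coefficients}\label{sec:ass}

\subsection{The nonlinear map}

\begin{hyp}\label{h:A}
The map $A(\omega_0,\cdot):\V\to\V$ is smooth and measurable in $\omega_0$. There are constants $\lambda>0$ and $C_j$ such that, for all values of the arguments,
\[
\zeta\cdot DA(\omega_0,\xi)\zeta\ge\lambda|\zeta|^2,\qquad|A(\omega_0,0)|\le C_0,\qquad|D^jA(\omega_0,\xi)|\le C_j\quad(j\ge1).
\]
Moreover $f\in C^\infty(\T^d;\V)$ and $\xi_0\in\V$.
\end{hyp}

We assume neither symmetry nor small contrast. Multiplying $A$ and $f$ by $\lambda/C_1^2$, we may suppose that
\[
B(\omega_0,\xi)=\xi-A(\omega_0,\xi)\qquad\text{satisfies}\qquad|DB|\le\theta<1 .
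\]
We write $B(e)$ for the field $x\mapsto B(\omega_x,e(x))$. Equation \eqref{eq:main} is equivalent to
\begin{equation}\label{eq:LS}
e_L=\xi_0+\Pi\big(f^\sharp+B(e_L)\big)
\end{equation}
in the medium $\omega^L$. The right-hand side is a contraction on $\ell^2(\T_L)$. Hence $e_L$ exists, is unique, and satisfies $\|e_L\|_\infty\le CL^{d/2}$.

\subsection{The homogenized equation}

By the spectral theorem, bounded multipliers act on stationary square integrable fields, with norm at most the supremum of the symbol. There is thus a unique stationary solution of $e_\infty[\xi]=\xi+\Pi B(e_\infty[\xi])$, which is the usual corrected gradient. The homogenized law is
\[
\bar A(\xi)=\E A(\omega_0,e_\infty[\xi](0)),\qquad\bar B=\mathrm{id}-\bar A .
\]
It is Lipschitz and uniformly monotone. Let $H=\xi_0+\nabla\bar u$ solve $\operatorname{div}(\bar A(H)-f)=0$ on $\T^d$, that is,
\begin{equation}\label{eq:hom}
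H=\xi_0+\bar\Pi\big(f+\bar B(H)\big).
\end{equation}

\begin{hyp}\label{h:H}
The function $H$ is smooth.
\end{hyp}

This is automatic if $f=0$, if $m=1$, or if $d=2$. In the first case $H$ is constant. In the other two, $\bar A$ is smooth by Lemma~\ref{l:hom} below, and one applies the De Giorgi--Nash or the Morrey estimate to the derivatives of $\bar u$, and then Schauder theory.

\subsection{Observables}

\begin{hyp}\label{h:Phi}
In \eqref{eq:obs}, $g\in C^\infty(\T^d)$. The function $\Phi$ is real valued, measurable in $\omega_0$ and smooth in $\xi$, and $|D^j\Phi(\omega_0,\xi)|\le C_j\jb\xi^{C_j}$ for all $j\ge0$.
\end{hyp}

We set $\bar\Phi(\xi)=\E\,\Phi(\omega_0,e_\infty[\xi](0))$ and $\bar\Ob=\int_{\T^d}g\,\bar\Phi(H)$. These are finite by Lemma~\ref{l:hom}.

\section{Main results}\label{sec:results}

\subsection{Regularity of the truncated equation}

For a bounded field $v$, let $e_r[v]$ be the bounded solution of
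\begin{equation}\label{eq:trunc}
e=v+K_rB(e),
\end{equation}
which exists by Lemma~\ref{l:det}. We set
\[
T_r[v]=B(e_r[v]),\qquad\Theta_r[v](x)=\Phi(\omega_x,e_r[v](x)).
\]
The components of $T_r$ and $e_r$ are particular cases of $\Theta_r$. A vector $\xi\in\V$ is identified with a constant field. The derivatives in $v$ are given by kernels:
\[
D^j\Theta_r[v](x)(\varphi_1,\dots,\varphi_j)=\sum_{y_1,\dots,y_j}D^j\Theta_r[v](x;y)\big(\varphi_1(x+y_1),\dots,\varphi_j(x+y_j)\big).
\]
We measure them by $[D^j\Theta_r[v](x)]_M=\sum_y|D^j\Theta_r[v](x;y)|\prod_i\jb{y_i/r}^M$.

\begin{theo}\label{t:reg}
Let Assumptions~\ref{h:A} and~\ref{h:Phi} hold, and let $\delta>0$ and $j,M\ge0$. Uniformly for $x\in\Z^d$ and $\xi$ in a bounded set,
\[
\sup_{\|v-\xi\|_\infty\le R^{-\delta}}\big[D^j\Theta_R[v](x)\big]_M\prec1 .
\]
This holds in the medium $\omega$, and in the medium $\omega^L$ for $R^2\le L\le4R^2$.
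\end{theo}

\subsection{Expansion of the cumulants}

\begin{theo}\label{t:main}
Let Assumptions~\ref{h:A} and~\ref{h:H} hold. Let $n\ge1$, and let $\Ob^1_L,\dots,\Ob^n_L$ be observables satisfying Assumption~\ref{h:Phi}. There are polynomials $P_j$, $j\ge(n-1)d$, such that for every $N$, as $L\to\infty$,
\begin{equation}\label{eq:expansion}
\Cum(\Ob^1_L,\dots,\Ob^n_L)=\sum_{j=(n-1)d}^{N}L^{-j}P_j(\log L)+o(L^{-N}).
\end{equation}
The polynomial $P_j$ is constant if $j<nd$. For $n=1$, $P_0=\bar\Ob^1$.
\end{theo}

In particular the cumulant of order $n$ is $O(L^{-(n-1)d})$, as for an average of $L^d$ independent variables. The theorem also gives an expansion of the weak error, and justifies extrapolation to any order.

\begin{cor}\label{c:weak}
Let $\varphi:\R^n\to\R$ be smooth with polynomially bounded derivatives, and write $\Ob_L=(\Ob_L^1,\dots,\Ob^n_L)$. There are polynomials $Q_j$ such that, for every $N$,
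\[
\E\varphi(\Ob_L)=\varphi(\bar\Ob)+\sum_{j=1}^NL^{-j}Q_j(\log L)+o(L^{-N}).
\]
Let $D$ bound the degrees of $Q_1,\dots,Q_N$, and define $c_i$ by $\sum_ic_iz^i=\prod_{j=1}^N\big(\frac{z-2^{-j}}{1-2^{-j}}\big)^{D+1}$. Then
\[
\sum_ic_i\,\E\varphi(\Ob_{2^iL})=\varphi(\bar\Ob)+o(L^{-N}).
\]
\end{cor}

\begin{proof}
By Theorem~\ref{t:main} and since $d\ge2$, the cumulants of order $q$ of $\Ob_L-\bar\Ob$ are $O(L^{-q})$. Moments are polynomials in the cumulants. Hence the moments of order $q$ are $O(L^{-q})$ and have expansions. Taylor's formula at $\bar\Ob$ gives the first claim. The second holds because the linear combination preserves constants and annihilates $L^{-j}\log^kL$ for $1\le j\le N$, $k\le D$.
\end{proof}

\begin{rem}
Logarithms do occur, already for $j=nd$. Take $d=m=2$, write $\xi=(\xi^1,\xi^2)$ with $\xi^i\in\R^2$, and let $\omega_x$ be uniform on $\{\pm1\}^2$. Set
\[
A(\omega_0,\xi)=\big(\xi^1,\ \xi^2-\kappa\psi(\xi^1_1)\omega_0\big),
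\]
where $\psi\in C_c^\infty(\R)$ satisfies $\psi(s)^2=2+s$ on $[-1,1]$ and $\kappa>0$ is small. Take $\xi_0=0$, $g(X)=\cos2\pi X_1$, $f=(g\mathbf e_1,0)$ and $\Phi=|\xi^2|^2$. Then $e_L^1=g^\sharp\mathbf e_1$ and $e_L^2=\kappa\Pi(\psi(g^\sharp)\omega)$. With $k_0=2\pi\mathbf e_1/L$ and $L\ge3$, Parseval's identity gives
\[
\E\,\Ob_L=\frac{\kappa^2}2\Big(1-\frac1{L^2}-\frac1{2L^2}\sum_{k}|\Pi(k+k_0)-\Pi(k)|_{\rm HS}^2\Big).
\]
The sum runs over the $L^2$ frequencies $k=2\pi\iota/L$, and $\Pi$ acts here on $\mathbb C^2$. The summand is at most $C\jb\iota^{-2}$. It is at least $c|\iota|^{-2}$ when $|\iota_1|\le|\iota_2|$ and $C\le|\iota|\le cL$. The sum is therefore comparable to $\log L$, and $P_2$ has degree one.
\end{rem}

\section{Proof of Theorem~\ref{t:reg}}\label{sec:reg}

\subsection{Formal arguments}

The contraction property of \eqref{eq:trunc} only gives bounds in $\ell^p$ for $p$ close to $2$. Passing to pointwise bounds costs a power of the cutoff. We pay this price at the much smaller scale $r=R^\nu$. The frequencies between $1/R$ and $1/r$ only see local averages of $T_r$, and these are close to their expectations. On this range the equation is therefore a small perturbation of a linear equation with constant coefficients. Its solution operator has norm of order $\log R$ on $\ell^\infty$. The total loss is $R^{C\nu}$, and $\nu$ is arbitrary.

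\subsection{Deterministic estimates}

From now on, the fields $v$ and the vectors $\xi$ stay in a fixed bounded set.

\begin{lemma}\label{l:det}
There is $p\in(2,4]$ such that the following holds for all $r\ge2$, all $x\in\Z^d$ and every medium.
\begin{enumerate}
\item[(i)] Let $s\in\{2,p\}$, $M\in\R$ and $w=\jb{(\cdot-x)/r}^M$. For every field $b$ of linear maps with $|b|\le\theta$,
\[
\|w(1-K_rb)^{-1}\varphi\|_s\le C_M\|w\varphi\|_s .
\]
\item[(ii)] Equation \eqref{eq:trunc} has a unique bounded solution. It is a smooth function of $v\in\ell^\infty$, and
\[
\|e_r[v]\|_\infty\le Cr^{d/p},\qquad\|\jb{(\cdot-x)/r}^{-d}e_r[v]\|_2\le Cr^{d/2}.
\]
\item[(iii)] We have $[D^j\Theta_r[v](x)]_M\le C_{j,M}r^{C_j}$. Suppose that two pairs, each made of a medium and a field $v$, coincide on the ball of center $x$ and radius $\varrho r$, with $\varrho\ge1$. Then the corresponding kernels differ by at most $C_{j,M,M'}r^{C_j}\varrho^{-M'}$ in the norm $[\,\cdot\,]_M$, for every $M'$.
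\end{enumerate}
\end{lemma}

We refer to the second assertion of (iii) as \emph{locality}.

\begin{proof}
The norm of $K_r$ is at most $1$ on $\ell^2$. It is bounded on $\ell^4$, uniformly in $r$, by the Mikhlin multiplier theorem. By interpolation we can choose $p$ so that $\theta\|K_r\|_{\ell^s\to\ell^s}\le\theta_1<1$ for $s\in\{2,p\}$.

Replace $w$ by the equivalent weight $\tilde w=\jb{(\cdot-x)/(\Lambda r)}^M$, with $\Lambda\ge1$. Then
\[
\Big|\frac{\tilde w(y)}{\tilde w(y')}-1\Big|\le\frac{C_M}\Lambda\,\frac{|y-y'|}r\,\jb{(y-y')/r}^{|M|}.
\]
By \eqref{eq:kernel}, $\tilde wK_r\tilde w^{-1}-K_r$ has norm at most $C_M/\Lambda$ on $\ell^s$. For large $\Lambda$, both $K_rb$ and $e\mapsto v+K_rB(e)$ are thus contractions on the weighted space. This proves (i). Taking $M=-d$ gives existence, uniqueness and the bounds in (ii).

Set $e=e_r[v]$, $b=DB(e)$ and $G=(1-K_rb)^{-1}$. By (i),
\begin{equation}\label{eq:Gcrude}
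|G(y,y')|\le C_M\jb{(y-y')/r}^{-M}.
\end{equation}
So $G$ is bounded on $\ell^\infty$, and the implicit function theorem gives smoothness. Differentiating \eqref{eq:trunc}, we get
\begin{equation}\label{eq:tree}
De=G,\qquad D^je=GK_r\sum_{\mathcal Q}D^{|\mathcal Q|}B(e)\big((D^{|Q|}e)_{Q\in\mathcal Q}\big)\quad(j\ge2).
\end{equation}
The sum runs over the partitions $\mathcal Q$ of $\{1,\dots,j\}$ with at least two blocks. Consequently $D^j\Theta_r$ is a finite sum of trees. Their edges carry $G$ or $K_r$, and their nodes carry derivatives of $B$ or $\Phi$ at $e$. Since $\jb{y+y'}\le2\jb y\jb{y'}$, the norm $[D^j\Theta_r]_M$ is bounded by a polynomial in $\|e\|_\infty$ and in the weighted row sums of $G$ and $K_r$. The degree of this polynomial does not depend on $M$. This gives the first bound in (iii).

For locality, interpolate linearly between the two maps $B$ and between the two fields $v$. All the above bounds persist along the interpolation. Denoting by a dot the derivative in the interpolation parameter, we have $\dot e=G(\dot v+K_r\dot B(e))$. The derivative of each tree is then a sum of trees containing a factor $\dot v$ or $D^i\dot B$. This factor lives at distance at least $\varrho r$ from $x$, and \eqref{eq:kernel} and \eqref{eq:Gcrude} provide the gain $\varrho^{-M'}$.
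\end{proof}

\subsection{Control of local averages}

In this subsection we write $S,K,T$ for $S_r,K_r,T_r$. Let $t[v]=DT[v]$, viewed as an operator. With $b=DB(e_r[v])$,
\[
t[v]=b(1-Kb)^{-1}=(1-bK)^{-1}b .
\]
In the medium $\omega$, define
\[
\bar B_r(\xi)=\E\,T[\xi](0),\qquad\tau_\xi=\E\,St[\xi]S,\qquad\phi_M(x)=r^{-d}\jb{x/r}^{-M}.
\]
By stationarity, $\tau_\xi$ is a convolution.

\begin{lemma}\label{l:avg}
There are $\gamma,\beta\in(0,1]$ such that the following holds for all $M$. In every medium, $|St[v]S(x,y)|\le C\phi_M(x-y)$. If $\varsigma=\sup_{y}\jb{(y-x)/r}^{-1}|v(y)-v'(y)|$, then
\begin{equation}\label{eq:holder}
|S(T[v]-T[v'])(x)|\le C\varsigma,\qquad|S(t[v]-t[v'])S(x,y)|\le C\varsigma^\gamma\phi_M(x-y).
\end{equation}
In the medium $\omega$,
\begin{equation}\label{eq:conc}
|ST[\xi](x)-\bar B_r(\xi)|\prec r^{-\beta},\qquad|(St[\xi]S-\tau_\xi)(x,y)|\prec r^{-\beta}\phi_M(x-y).
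\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{l:det}(i) with $s=2$. Let $e,e'$ correspond to $v,v'$. Then $e-e'=(1-K\tilde b)^{-1}(v-v')$ for an averaged derivative $\tilde b$ of $B$. Therefore
\[
\|\jb{(\cdot-x)/r}^{-d-1}(e-e')\|_2\le Cr^{d/2}\varsigma ,
\]
which gives the first part of \eqref{eq:holder}.

Next, $t[v]-t[v']=(1-bK)^{-1}(b-b')(1-Kb')^{-1}$. By Lemma~\ref{l:det}(i), the fields $(1-Kb^T)^{-1}S(x,\cdot)$ and $(1-Kb')^{-1}S(\cdot,y)$ have weighted $\ell^p$ norms at most $Cr^{-d+d/p}$. The weights are arbitrary polynomial weights at scale $r$, centered at $x$ and $y$ respectively. Let $1/q=1-2/p$, so that $q\ge2$. Since $|b-b'|^q\le C|e-e'|^2$,
\[
\|\jb{(\cdot-x)/r}^{-d-1}(b-b')\|_q\le Cr^{d/q}\varsigma^{2/q}.
\]
H\"older's inequality gives the second part of \eqref{eq:holder}, with $\gamma=2/q$.

Let now $v$ be deterministic and $X=ST[v](x)$. Resample $\omega_w$. For an averaged derivative $\tilde b$ depending on $w$,
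\[
T^w-T=(1-\tilde bK)^{-1}\big(\mathbf 1_{\{w\}}(B^w(e)-B(e))\big).
\]
The $\ell^p$ bound just used yields
\[
|X^w-X|\le Cr^{-d+d/p}\jb{(w-x)/r}^{-d}(1+|e(w)|).
\]
By Lemma~\ref{l:det}(ii), $\sum_w|X^w-X|^2\le Cr^{-2\beta_0}$ with $\beta_0=d/2-d/p>0$. Hence $X-\E X\prec r^{-\beta_0}$ by \eqref{eq:ES}.

Finally, for a unit vector $a\in\V$ let $\varphi=r^dS(\cdot,y)a$, which is a bounded field. By \eqref{eq:holder}, for $0<s\le1$,
\[
r^d(St[\xi]S)(x,y)a=s^{-1}\big(ST[\xi+s\varphi]-ST[\xi]\big)(x)+O(s^\gamma).
\]
With $s=r^{-\beta_0/2}$, the fluctuation of the left-hand side is $O_\prec(r^{-\beta_0\gamma/2})$. Taking the geometric mean with the deterministic bound gives \eqref{eq:conc}, with $\beta=\min(1,\beta_0\gamma/4)$.
\end{proof}

By locality, the first estimate in \eqref{eq:conc}, and the second one summed over $y$, also hold in the medium $\omega^L$ when $L\ge r^2$.

\begin{lemma}\label{l:inv}
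Let $r$ be large, $R\in[r,\infty]$ and $J=K_R-K_r$, where $K_\infty=\Pi$. The symbols satisfy
\[
|(1-J(k)\tau_\xi(k))^{-1}|\le C\qquad\text{for all }k\ne0 .
\]
\end{lemma}

\begin{proof}
Let $t=t[\xi]$. We have the factorization
\begin{equation}\label{eq:factor}
1-K_Rb=(1-Jt)(1-K_rb).
\end{equation}
It shows that $(1-Jt)^{-1}$ has norm at most $2/(1-\theta)$ on $\ell^2$. Since $J=SJ=JS$,
\[
(1-JStS)^{-1}=1+Jt(1-Jt)^{-1}S
\]
is uniformly bounded too. For deterministic $\varphi\in\ell^2$, \eqref{eq:conc} gives $\|(StS-\tau_\xi)\varphi\|_2\prec r^{-\beta}\|\varphi\|_2$. Taking expectations in $\|\varphi\|_2\le C\|(1-JStS)\varphi\|_2$, we get $\|\varphi\|_2\le2C\|(1-J\tau_\xi)\varphi\|_2$ for large $r$. The symbol is continuous away from $0$, and the claim follows.
\end{proof}

\subsection{Conclusion of the proof}

By locality it is enough to treat the medium $\omega^L$. Fix a small $\nu<\min(1,\delta/\beta)$. Set $r=R^\nu$, $J=K_R-K_r$ and $S=S_r$, and let $\tau_\xi$ be defined at scale $r$. Only one period has to be controlled. So, outside an event of negligible probability,
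\begin{equation}\label{eq:good}
\|ST_r[\xi]-\bar B_r(\xi)\|_\infty+\|St[\xi]S-\tau_\xi\|_{\ell^\infty\to\ell^\infty}\le r^{-\beta/2}.
\end{equation}
We work on this event.

Let $Z=(1-J\tau_\xi)^{-1}J$. Its symbol is supported in $1/(2R)\le|k|\le1/r$. It obeys the same derivative bounds as $\Pi$, by Lemma~\ref{l:inv} and the kernel bound on $\tau_\xi$. Hence $Z$ has norm at most $C\log R$ on $\ell^\infty$. It annihilates constants, and $Z=SZS$.

Let $\|v-\xi\|_\infty\le R^{-\delta}$. On the set of fields $y$ with $Sy=y$ and $\|y\|_\infty\le r^{-\beta/4}$, consider the map
\[
y\longmapsto Z\big(T_r[v+y]-\tau_\xi y\big).
\]
By \eqref{eq:holder} and \eqref{eq:good}, its value at $0$ has norm at most $Cr^{-\beta/2}\log R$, and its Lipschitz constant is at most $Cr^{-\beta\gamma/4}\log R$. It therefore has a fixed point $y$. Applying $1-J\tau_\xi$ gives $y=JT_r[v+y]$. Thus $e_R[v]=e_r[v+y]$ by uniqueness, and
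\[
\|e_R[v]\|_\infty\le Cr^{d/p}.
\]

Let $b=DB(e_R[v])$, $t=t[v+y]$ and $V=StS-\tau_\xi$. The series $Y=\sum_{i\ge0}(ZV)^iZ$ converges on $\ell^\infty$, with norm at most $C\log R$. It satisfies $Y=SY$ and $(1-J\tau_\xi)Y=J+JVY$, that is, $(1-Jt)Y=J$. By \eqref{eq:factor},
\[
(1-K_Rb)^{-1}=(1-K_rb)^{-1}(1+Yt).
\]
By \eqref{eq:Gcrude} at scale $r$, this operator has norm at most $Cr^{2d}\log R$ on $\ell^\infty$.

To estimate its row sums with the weight $\jb{\cdot/R}^M$, use this bound up to distance $R^{1+\nu}$, and use \eqref{eq:Gcrude} at scale $R$ beyond. They are at most $CR^{(2d+M+1)\nu}$. The tree formula \eqref{eq:tree} now gives $[D^j\Theta_R[v](x)]_M\le CR^{C_{j,M}\nu}$, for all $x$ and all $v$ as above. On the exceptional event we use Lemma~\ref{l:det}(iii). Since $\nu$ is arbitrary, Theorem~\ref{t:reg} follows.\qed

\subsection{Consequences for the homogenized law}

\begin{lemma}\label{l:hom}
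The map $\bar B$ is smooth, and $\|\bar B_R-\bar B\|_{C^j}\prec R^{-\beta}$ on bounded sets, for every $j$. Moreover $\E\,\Theta_R[\xi](0)\to\bar\Phi(\xi)$ locally uniformly.
\end{lemma}

\begin{proof}
For the constant background $\xi$, all fields are stationary, and
\[
e_\infty-e_R=\Pi\big(B(e_\infty)-B(e_R)\big)+\Pi_R\big(S_RT_R[\xi]-\bar B_R(\xi)\big).
\]
By contraction and \eqref{eq:conc}, $\|e_\infty(0)-e_R(0)\|_{L^2(\Omega)}\prec R^{-\beta}$. Hence $|\bar B_R-\bar B|\prec R^{-\beta}$.

By Theorem~\ref{t:reg}, all derivatives of $\bar B_R$ are $O_\prec(1)$. Interpolation between $C^0$ and $C^{j'}$, with $j'$ large, gives $\|\bar B_R-\bar B_{2R}\|_{C^j}\prec R^{-\beta}$. We then sum over dyadic scales. Similarly, $e_R(0)\prec1$ and interpolation between $L^2(\Omega)$ and $L^{q'}(\Omega)$ show that $e_R(0)\to e_\infty(0)$ in every $L^q(\Omega)$, locally uniformly in $\xi$. This gives the last claim.
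\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{sec:exp}

In this section $R$ is large, $L$ is an integer with $R^2\le L\le4R^2$, and
\[
\hbar=R/L\in[1/(4R),1/R],\qquad h=H^\sharp .
\]
The medium is $\omega^L$ unless otherwise stated. All truncated objects are taken at scale $R$, and we drop this index from $S,K,T,\Theta$. We denote by $W$ the space of fields on $\T_L$ whose Fourier transform is supported in the ball of radius $1/R$.

\subsection{Operators on the low frequencies}

A symbol $\sigma(X,k,\hbar)$, with $X\in\T^d$, $k\in2\pi\Z^d$ and $\hbar\in(0,1]$, is called \emph{admissible} if $\sigma(X,0,\hbar)$ is smooth on $\T^d\times[0,1]$ and
\[
\sigma(X,k,\hbar)=\Sigma\big(X,k/|k|,1/|k|,\hbar|k|\big)\qquad(k\ne0).
\]
Here $\Sigma$ is smooth on $\T^d\times\mathbb S^{d-1}\times[0,1]\times[0,\infty)$ and vanishes when its last variable is at least $2$. We let $\|\sigma\|_M$ be the sum of the $C^M$ norms of these two functions. The symbol defines a kernel and an operator on periodic fields:
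\[
\mathcal K_\sigma(X,Y)=\sum_k\sigma(X,k,\hbar)e^{\mathrm ik\cdot(X-Y)},\qquad\varphi\longmapsto L^{-d}\sum_{y\in\T_L}\mathcal K_\sigma(\cdot/L,y/L)\varphi(y).
\]
We have $|\mathcal K_\sigma(X,Y)|\le C(\hbar+|X-Y|)^{-d}$, so the operator has norm at most $C\log R$ on $\ell^\infty$. The constant is controlled by some $\|\sigma\|_M$. The same bounds hold for any symbol of order $0$ supported in $\hbar|k|\le2$.

Let $\tau$ be the operator with kernel $\tau_{h(x)}(x,y)$. The operators $\chi_R$, $\Pi_R$ and $\tau$ have admissible symbols. The symbol of $\Pi_R$ is $\mathsf p=\chi(\hbar k)\Pi(\hbar k/R)$, and that of $\tau$ is
\[
\mathsf t=\chi(\hbar k/2)^2\sum_y\E\,DT[H(X)](0;y)\,e^{\mathrm i\hbar k\cdot y/R},
\]
where the expectation is taken in the medium $\omega$. These symbols depend on $R$, but depend on $L$ only through $\hbar$. All their norms are $O_\prec(1)$, by Theorem~\ref{t:reg}.

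We shall use the following consequence of the decay of Fourier coefficients. If a function $F$ on a torus satisfies $\|F\|_{C^l}\prec R^C\hbar^{-l}$ for every $l$, with $C$ fixed, then
\begin{equation}\label{eq:riemann}
\text{its Riemann sum of mesh $1/L$ differs from its integral by a negligible quantity.}
\end{equation}

\begin{lemma}\label{l:param}
There is an admissible symbol $\mu$, depending on $R$ and with all norms $O_\prec(1)$, whose operator $\mathcal M$ satisfies
\[
\|(1-\Pi_R\tau)(1+\Pi_R\mathcal M)\varphi-\varphi\|_\infty\prec R^{-\beta}\|\varphi\|_\infty,\qquad\varphi\in W .
\]
\end{lemma}

\begin{proof}
We first work on $\T^d$, with the standard pseudodifferential calculus \cite{RT,Sh}. Let $\bar b=D\bar B(H)$. Since $D\bar A$ is uniformly positive, $1-\bar\Pi\bar b$ is elliptic and invertible on $L^2$, and so is $1-\bar b\bar\Pi$. Hence
\[
\bar Z=(1-\bar b\bar\Pi)^{-1}\bar b
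\]
is a classical pseudodifferential operator of order $0$. Its full symbol $\bar z$ is, for $k\neq0$, a smooth function of $(X,k/|k|,1/|k|)$. Its principal symbol is $\bar{\mathsf m}=(1-\bar b\bar\Pi(k))^{-1}\bar b$. By Lemma~\ref{l:inv}, applied with $r$ equal to the present $R$ and $J=\Pi_R$, the symbol $\mathsf m=(1-\mathsf t\mathsf p)^{-1}\mathsf t$ is admissible, with norms $O_\prec(1)$.

Let $\mathcal S^s$ be the class of symbols of order $s$ whose seminorms are all $O_\prec(1)$. At $\hbar|k|=0$, the symbols $\mathsf p$ and $\mathsf t$ equal $\bar\Pi$ and $D\bar B_R(H)$. By Lemma~\ref{l:hom},
\[
\mathsf p-\bar\Pi,\quad\mathsf t-\bar b,\quad\mathsf m-\bar{\mathsf m}\ \in\ \mathcal E:=\hbar\mathcal S^1+R^{-\beta}\mathcal S^0 .
\]
Write $\equiv$ for equality modulo operators with symbol in $R^{-\beta}\mathcal S^0$. The remainder in the composition formula gains one order, and $\hbar\le R^{-\beta}$. So, when one factor is in $\mathcal E$ and the other has order $0$, composition is $\equiv$ to multiplication of symbols, and $\bar z$ may be replaced by $\bar{\mathsf m}$. Therefore
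\begin{align*}
(1-\Op(\mathsf t\mathsf p))\big(\bar Z+\Op(\mathsf m-\bar{\mathsf m})\big)
&=\bar b+\Op(\bar b\bar\Pi-\mathsf t\mathsf p)\bar Z+(1-\Op(\mathsf t\mathsf p))\Op(\mathsf m-\bar{\mathsf m})\\
&\equiv\bar b+\Op\big((1-\mathsf t\mathsf p)\mathsf m-(1-\bar b\bar\Pi)\bar{\mathsf m}\big)=\Op(\mathsf t).
\end{align*}

Take $\mu=(\bar z+\mathsf m-\bar{\mathsf m})\chi(\hbar k/2)$. Apply the last identity to the trigonometric polynomial interpolating $\varphi\in W$, and restrict to the lattice. By \eqref{eq:riemann}, composing operators on the lattice rather than on $\T^d$ makes a negligible error. Thus
\[
\|((1-\tau\Pi_R)\mathcal M-\tau)\varphi\|_\infty\prec R^{-\beta}\|\varphi\|_\infty .
\]
We conclude with the identity $(1-\Pi_R\tau)(1+\Pi_R\mathcal M)-1=\Pi_R((1-\tau\Pi_R)\mathcal M-\tau)$.
\end{proof}

\subsection{Approximation of the observables by polynomials}

For $z\in W$ and $N\ge1$, define
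\[
\Theta^N(z)(x)=\sum_{j<N}\frac1{j!}D^j\Theta[h(x)](x)\big(v_x,\dots,v_x\big),\qquad v_x=h-h(x)+z .
\]
Here $h(x)$ stands for a constant field. Define $T^N(z)$ in the same way, and set $\delta=\beta/3$. We claim that
\begin{equation}\label{eq:taylor}
\sup_{\|z\|_\infty\le R^{-\beta/2}}\big\|\Theta[h+z]-\Theta^N(z)\big\|_\infty\prec R^{-N\delta}.
\end{equation}
Indeed, by Lemma~\ref{l:det}(iii), setting $v_x$ to zero outside the ball of center $x$ and radius $R^{3/2}$ changes both terms at $x$ negligibly. Inside this ball, $|v_x|\le CR^{-1/2}+R^{-\beta/2}\le R^{-\delta}$. Taylor's formula and Theorem~\ref{t:reg} then give the bound at $x$, and we take the maximum over $\T_L$.

Define the residual
\[
\Res(z)=\chi_R(\xi_0-h)+\Pi_R\big(f^\sharp+T[h+z]\big)-z\ \in W .
\]
Let $\Res^N(z)$ be the same expression with $T^N(z)$ in place of $T[h+z]$. We consider the iteration
\begin{equation}\label{eq:iter}
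z_0=0,\qquad z_{l+1}=z_l+(1+\Pi_R\mathcal M)\Res^N(z_l).
\end{equation}

\begin{propo}\label{p:poly}
For every $N'$ there are $N$ and $l$, independent of $R$ and $L$, such that $\|z_l\|_\infty\prec R^{-\beta}$ and
\[
\Ob_L=\mathcal P_L+O_\prec(R^{-N'}),\qquad\mathcal P_L=L^{-d}\sum_{x\in\T_L}g(x/L)\,\Theta^N(z_l)(x).
\]
\end{propo}

\begin{proof}
Apply \eqref{eq:conc} and \eqref{eq:holder} at each $x\in\T_L$, with $\xi=h(x)$. Together with Lemma~\ref{l:hom}, this gives
\begin{equation}\label{eq:frozen}
\|ST[h]-\bar B(H)^\sharp\|_\infty\prec R^{-\beta},\qquad\sup_{\|z\|_\infty\le R^{-\beta/2}}\|St[h+z]S-\tau\|_{\ell^\infty\to\ell^\infty}\prec R^{-\beta\gamma/2}.
\end{equation}
For a smooth function $F$, we have $\Pi_RF^\sharp=(\bar\Pi F)^\sharp+O(\hbar)$ and $\chi_RF^\sharp=F^\sharp+O(\hbar)$. Hence \eqref{eq:hom} and \eqref{eq:frozen} yield $\|\Res(0)\|_\infty\prec R^{-\beta}$.

Let $y=z_{l+1}-z_l$, which belongs to $W$. Suppose that $z_l$ and $z_{l+1}$ have norm at most $R^{-\beta/2}$. By \eqref{eq:frozen} and Lemma~\ref{l:param},
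\begin{align*}
\Res(z_{l+1})&=\Res(z_l)-y+\int_0^1\Pi_RS\,t[h+z_l+sy]\,Sy\,ds\\
&=\Res(z_l)-\Res^N(z_l)+O_\prec(R^{-\beta\gamma/2})\,\|\Res^N(z_l)\|_\infty .
\end{align*}
Take $N\ge3$ and use \eqref{eq:taylor}. By induction on $l$,
\[
\|z_l\|_\infty\prec R^{-\beta},\qquad\|\Res(z_l)\|_\infty\prec R^{-\beta-l\beta\gamma/2}+R^{-N\delta}.
\]
At each step, the size condition on $z_l$ and $z_{l+1}$ fails only with negligible probability. On that event all quantities have deterministic polynomial bounds.

Let $\hat e=e_R[h+z_l]$. Then
\[
\xi_0+\Pi(f^\sharp+B(\hat e))-\hat e=\Res(z_l)+Kf^\sharp+(1-\chi_R)(\xi_0-h),
\]
and the last two terms are negligible. Since \eqref{eq:LS} is a contraction on $\ell^2(\T_L)$, we get $\|e_L-\hat e\|_\infty\le CL^{d/2}\|\Res(z_l)\|_\infty$, up to a negligible term. Both $e_L$ and $\hat e$ are bounded by a fixed power of $R$. Assumption~\ref{h:Phi} and \eqref{eq:taylor} give the result for $N$ and $l$ large.
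\end{proof}

\subsection{Treatment of the cumulants}

We use the following lemma, which is proved in Section~\ref{sec:graph}.

\begin{lemma}\label{l:graph}
Consider an oriented multigraph with $c$ vertices, $E$ edges and cycle rank $\rho$. Self-loops are allowed. The edge $l$ joins $l_-$ to $l_+$ and carries a scalar admissible symbol $\sigma_l$. Let $\varphi$ be smooth on $(\T^d)^c\times[0,1]$. For every $N$,
\[
\hbar^{d\rho}\int_{(\T^d)^c}\varphi(X,\hbar)\prod_l\mathcal K_{\sigma_l}(X_{l_+},X_{l_-})\,dX=\sum_{j<N}\hbar^jp_j(\log\hbar)+O\big(\hbar^N\jb{\log\hbar}^E\big).
\]
The $p_j$ are polynomials of degree at most $E$, and are constant for $j<d$. Their coefficients and the constant in the remainder are bounded by $C\|\varphi\|_{C^M}\prod_l\|\sigma_l\|_M$, where $C$ and $M$ depend only on $d$, $N$ and the graph.
\end{lemma}

\subsubsection*{Decomposition into trees}
Expand \eqref{eq:iter} and write all tensors in components. Then $\mathcal P_L$ is a finite sum of terms indexed by rooted trees, and the list of trees does not depend on $R$ or $L$. Each node $a$ has a base point $x_a\in\T_L$ and a weight of one of two types.
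\begin{itemize}
\item A deterministic weight is an entry of $\xi_0$, $h(x_a)$ or $f^\sharp(x_a)$, or the number $1$. The last case accounts for the composition of two operators.
\item A random weight is an entry of $D^j\Theta[h(x_a)](x_a;y_1,\dots,y_j)$ or of $D^jT[h(x_a)](x_a;y_1,\dots,y_j)$, with offsets $y_i\in\Z^d$. Each of the $j$ arguments is occupied by a child or by a factor $h(x_a+y_i)-h(x_a)$.
\end{itemize}
A child $a'$ is attached to $a$ by a factor $L^{-d}\mathcal K_\sigma((x_a+y_i)/L,x_{a'}/L)$, with no offset if $a$ is deterministic. Here $\sigma$ is an entry of the symbol of $\chi_R$, $\Pi_R$ or $\mathcal M$. The root has the additional factor $L^{-d}g(x_a/L)$. All base points and offsets are summed.

Take one tree for each of the $n$ observables, with $\nu$ nodes in total. By the Leonov--Shiryaev formula, the joint cumulant is a sum over partitions of the nodes into clusters, each cluster contributing the joint cumulant of its weights. Fix such a partition, with $c$ clusters. Contracting each cluster to a vertex gives a connected graph with $\nu-n$ edges. Its cycle rank is
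\begin{equation}\label{eq:rank}
\rho=\nu-n-c+1 .
\end{equation}

\subsubsection*{Control of one cluster}
Consider $q$ random weights in the medium $\omega$, with base points $0,x'_2,\dots,x'_q$, offsets $y$, and constant backgrounds $\xi_1,\dots,\xi_q$. Denote their cumulant by $\kappa(\xi;x',y)$. It does not depend on $L$. For all $M$ and $\alpha$, we claim that
\begin{equation}\label{eq:cluster}
\sum_{x',y}\jb{(x',y)/R}^M\sup_\xi|\partial_\xi^\alpha\kappa(\xi;x',y)|\prec R^{(q-1)d},
\end{equation}
where the supremum is over a fixed ball.

A derivative in $\xi_i$ raises the order of the corresponding kernel by one and sums over the new offset. By the Sobolev embedding in $\xi$, it therefore suffices to prove the bound for fixed $\xi$. Let $\Delta$ be the diameter of the set of base points.

If $\Delta\le R^{1+\eta}$, bound the cumulant by products of moments and sum over $y$ using Theorem~\ref{t:reg}. There are $O(R^{(q-1)d(1+\eta)})$ such configurations.

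If $\Delta>R^{1+\eta}$, the base points split into two groups at distance at least $\Delta/q$. In each weight, replace the medium by a fixed value outside the ball of radius $\Delta/(3q)$ around its base point. The two groups become independent, and the cumulant vanishes. By locality, the weighted sum over $y$ of the original cumulant is $O(R^C(\Delta/R)^{-M'})$ for every $M'$. This proves \eqref{eq:cluster}.

The same argument applies in the medium $\omega^L$, with the distance of the torus. It shows that clusters of diameter larger than $L/10$ contribute negligibly. For the other configurations, lift the base points to $\Z^d$, relative to the first base point of the cluster. By locality, $\omega^L$ may then be replaced by $\omega$. Finally, the sum over the relative positions may be extended to $\Z^d$. Each of these changes makes a negligible error, because the edge kernels are bounded by a fixed power of $R$.

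\subsubsection*{Passage to integrals}
Let $LX_1,\dots,LX_c$ be the first base points of the clusters. Every other point occurring in the cluster $i$ has macroscopic position $X_i+\hbar w$, where $Rw$ is a relative position $x'$ or a sum $x'+y$. By \eqref{eq:riemann} and \eqref{eq:cluster}, the sums over the $X_i$ may be replaced by integrals. There is one factor $L^{-d}$ for each node. Up to a negligible error, the contribution of the partition is thus
\begin{equation}\label{eq:amp}
\hbar^{d(\nu-c)}R^{-d(\nu-c)}\sum_{x',y}\int_{(\T^d)^c}\varphi_{x',y}(X,\hbar)\prod_l\mathcal K_{\sigma_l}\big(X_{l_+}+\hbar w_l,X_{l_-}+\hbar w'_l\big)\,dX .
\end{equation}
The function $\varphi_{x',y}$ is the product of the cumulants $\kappa$, evaluated at the backgrounds $H(X_i+\hbar w)$, and of the factors involving $g$, $f$, $H$ and $\xi_0$. It is smooth on $(\T^d)^c\times[0,1]$. By \eqref{eq:cluster}, for all $M$,
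\[
R^{-d(\nu-c)}\sum_{x',y}\jb{(x',y)/R}^M\|\varphi_{x',y}\|_{C^M}\prec1 .
\]
The shifted kernel in \eqref{eq:amp} has the symbol $\sigma_l(X+\hbar w_l,k,\hbar)e^{\mathrm i\hbar k\cdot(w_l-w_l')}$. This symbol is admissible, because $\hbar=(1/|k|)(\hbar|k|)$. Its norms grow polynomially in $w_l,w_l'$. By \eqref{eq:rank}, $\hbar^{d(\nu-c)}=\hbar^{(n-1)d}\hbar^{d\rho}$.

We can therefore apply Lemma~\ref{l:graph} and sum over $x',y$, over the partitions and over the trees. For every $N''$,
\begin{equation}\label{eq:Rexp}
\Cum(\mathcal P^1_L,\dots,\mathcal P_L^n)=\hbar^{(n-1)d}\sum_{j<N''}\hbar^jp_{j,R}(\log\hbar)+O_\prec(R^{-N''}).
\end{equation}
The polynomials $p_{j,R}$ depend on $R$ but not on $L$. Their degrees are bounded independently of $R$, and they are constant for $j<d$.

\subsection{Conclusion of the proof of Theorem~\ref{t:main}}

Let $C(L)$ be the left-hand side of \eqref{eq:expansion}, and fix $N$. For an integer $D$, let $\mathcal F$ be the span of the functions
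\[
L^{-j}\log^kL,\qquad(n-1)d\le j\le D,\quad0\le k\le D,\quad k=0\text{ if }j<nd .
\]
This space is invariant under dilations of $L$.

Apply Proposition~\ref{p:poly} and \eqref{eq:Rexp} with $R=2^{i/2}$, and with $N',N''$ large. For a suitable $D$ and every large $i$, we obtain $F_i\in\mathcal F$ such that
\[
|C(L)-F_i(L)|\le C2^{-iN}\qquad\text{for all integers }L\in[2^i,2^{i+2}].
\]
In particular, $t\mapsto(F_{i+1}-F_i)(2^it)$ is $O(2^{-iN})$ on $[2,4]\cap2^{-i}\Z$. For large $i$, this set contains a fixed finite set on which the supremum is a norm on $\mathcal F$. Let $a^i_{jk}$ be the coefficient of $L^{-j}\log^kL$ in $F_i$. It follows that
\[
|a^{i+1}_{jk}-a^i_{jk}|\le Ci^D2^{i(j-N)} .
\]
For $j<N$, the sequence $a^i_{jk}$ converges to a limit $a_{jk}$, with error at most $Ci^D2^{i(j-N)}$. For $j\ge N$, we have $|a^i_{jk}|\le Ci^{D+1}2^{i(j-N)}$. Hence
\[
C(L)=\sum_{j<N}\sum_ka_{jk}L^{-j}\log^kL+O\big(L^{-N}\log^{2D+1}L\big).
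\]
The coefficients of an asymptotic expansion are unique, so they do not depend on $N$. This proves \eqref{eq:expansion}, with $P_j$ constant for $j<nd$.

Finally, Proposition~\ref{p:poly} and \eqref{eq:taylor} give
\[
\Ob_L=L^{-d}\sum_xg(x/L)\,\Theta[h(x)](x)+O_\prec(R^{-\delta}).
\]
By locality and Lemma~\ref{l:hom}, $\E\,\Ob_L\to\bar\Ob$. This identifies $P_0$ when $n=1$.\qed

\subsection{An auxiliary result}\label{sec:graph}

\begin{proof}[Proof of Lemma~\ref{l:graph}]
\emph{Decomposition into scales.} Choose $\psi\in C_c^\infty((2,4))$ with $\int\psi(s)\,ds/s=1$. For $|k|\ge2\pi$, we have $\int_0^1\psi(s|k|)\,ds/s=1$. Let $\Gamma_l(X,\cdot,s,t)$ be the inverse Fourier transform of
\[
\zeta\longmapsto\psi(|\zeta|)\,\Sigma_l\big(X,\zeta/|\zeta|,s/|\zeta|,t|\zeta|\big).
\]
The function $\Gamma_l$ is smooth on $\T^d\times\R^d\times[0,1]^2$. In its second variable it is a Schwartz function, and all its moments vanish. The displayed symbol is zero for $t\ge1$. By Poisson summation,
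\[
\mathcal K_{\sigma_l}(X,Y)=\sigma_l(X,0,\hbar)+\int_\hbar^1s^{-d}\sum_{\iota\in\Z^d}\Gamma_l\Big(X,\frac{X-Y+\iota}s,s,\frac\hbar s\Big)\frac{ds}s .
\]
The first term can be absorbed into $\varphi$. This deletes the edge and does not increase the cycle rank. If no edge remains, the result is Taylor's formula in $\hbar$. We may therefore keep only the second term on every edge, with $E\ge1$.

\emph{Sectors.} Split the integral according to the order of the scales. After relabelling the edges, $\hbar\le s_1\le\dots\le s_E\le1$. Introduce
\[
t_0=\hbar/s_1,\qquad t_l=s_l/s_{l+1}\quad(1\le l<E),\qquad t_E=s_E .
\]
These variables lie in $[0,1]$, and their product is $\hbar$. The quantities $\hbar$, $s_l$, $\hbar/s_l$, and $s_{l'}/s_l$ for $l'<l$, are monomials in them.

Build a spanning forest by examining the edges in increasing order, and keeping an edge if it creates no cycle. Exactly $\rho$ edges are rejected. The endpoints of a rejected edge $l$ are joined by a path, possibly empty, of forest edges $l'<l$. As integration variables, take one root position in each component and, for each forest edge,
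\[
w_l=(X_{l_+}-X_{l_-}+\iota)/s_l\in\R^d .
\]
This unfolds the sum over $\iota$, and the Jacobian cancels the factor $s_l^{-d}$. Each vertex position is a root position plus a sum of terms $\pm s_lw_l$. A rejected edge contributes
\[
s_l^{-d}\sum_\iota\Gamma_l\Big(X_{l_+},\ \sum_{l'}\pm\frac{s_{l'}}{s_l}w_{l'}+\frac\iota{s_l},\ s_l,\ \frac\hbar{s_l}\Big).
\]
The sum over $\iota\ne0$ vanishes to infinite order at $s_l=0$. So the sum over $\iota$ is smooth in $t\in[0,1]^{E+1}$, and its derivatives grow polynomially in the $w_{l'}$. This growth is compensated by the Schwartz factors of the forest edges.

The prefactor $\hbar^{d\rho}$ turns the remaining factors $s_l^{-d}$ into monomials $(\hbar/s_l)^d$. After integration over the positions, the sector contributes
\begin{equation}\label{eq:sector}
\int_{t_0t_1\cdots t_E=\hbar}\Psi(t_0,\dots,t_E)\,\frac{dt_1}{t_1}\cdots\frac{dt_E}{t_E},
\end{equation}
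where $\Psi$ is smooth on $[0,1]^{E+1}$. Each of its $C^{M'}$ norms is bounded by $C\|\varphi\|_{C^M}\prod_l\|\sigma_l\|_M$ for some $M$.

Let $l_*$ be the last rejected edge, with $l_*=0$ if there is none. Then $\Psi$ contains the factor $(t_0\cdots t_{l_*-1})^d$. If $l_*<E$, the edge $l=l_*+1$ lies on none of the paths above. Apart from the second argument of $\Gamma_l$, the variable $w_l$ then enters only through $s_lw_l$, in smooth functions of the positions. Taylor's formula and the vanishing moments give an additional factor $O(s_l^d)$, and $s_l=t_{l_*+1}\cdots t_E$. Thus
\begin{equation}\label{eq:vanish}
|\Psi(t)|\le C\prod_{l\ne l_*}t_l^d .
\end{equation}

\emph{Expansion.} Apply Taylor's formula of order $N$ in each variable. Then $\Psi$ is a finite sum of terms
\[
\Psi_{I,\alpha}\big((t_l)_{l\notin I}\big)\prod_{l\in I}t_l^{\alpha_l},\qquad0\le\alpha_l<N,\qquad|\Psi_{I,\alpha}|\le C\varpi^N,\qquad\varpi=\prod_{l\notin I}t_l ,
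\]
indexed by subsets $I$ of $\{0,\dots,E\}$. The term $I=\emptyset$ contributes $O(\hbar^N\jb{\log\hbar}^E)$ to \eqref{eq:sector}.

For $I\ne\emptyset$, integrate first over the variables in $I$, whose product is $u=\hbar/\varpi$. The result is the multiplicative convolution of the functions $t^{\alpha_l}\mathbf 1_{(0,1]}(t)$, whose Mellin transform is $\prod_{l\in I}(z+\alpha_l)^{-1}$. On $(0,1]$ it is therefore a linear combination of the functions $u^j\log^ku$, where $j$ is one of the $\alpha_l$ and $k$ is smaller than its multiplicity. We are left with
\[
\int_{\varpi\ge\hbar}\Psi_{I,\alpha}\,(\hbar/\varpi)^j\log^k(\hbar/\varpi)\prod_{l\notin I}\frac{dt_l}{t_l}.
\]
Since $j<N$, the integral over the whole cube converges. It equals $\hbar^j$ times a polynomial in $\log\hbar$ of degree at most $k$. The region $\varpi<\hbar$ contributes $O(\hbar^N\jb{\log\hbar}^E)$.

By \eqref{eq:vanish}, only terms with $\alpha_l\ge d$ for all $l\in I\setminus\{l_*\}$ occur. An exponent $j<d$ thus has multiplicity one, and carries no logarithm. All the constants are bounded by a fixed $C^{M'}$ norm of $\Psi$, which completes the proof.
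\end{proof}

\end{document}
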